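\documentclass{amsart}
\usepackage{amssymb, amsmath}

\renewcommand{\baselinestretch}{1.1}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\oo}{\mathcal O}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[A polynomial bound in Waring's problem for forms]{A polynomial bound in Waring's problem for integral quadratic and hermitian forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11E12, 11E25, 11E39}
\keywords{Waring's problem, $g$-invariants, sums of squares, sums of norms}

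\begin{abstract}
Let $g_\z(n)$ be the least number of squares of integral linear forms that suffices to express every sum of such squares in $n$ variables, and let $g_\oo^*(n)$ be its analogue for sums of norms over the ring of integers $\oo$ of an imaginary quadratic field. Beli, Chan, Icaza and Liu bounded these numbers by an exponential of $\sqrt n$, assuming class number 1 in the hermitian case. We give a short proof of their theorem which uses only elementary counting and Lagrange's Four-Square Theorem. It yields the stronger bound $O(n^2(\log n)^2)$, with an absolute constant and with no condition on the class number.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

By Lagrange's theorem, four squares are enough to express any positive integer. In 1930 Mordell \cite{Mordell30} asked for the corresponding statement about quadratic forms and squares of integral linear forms. Positivity alone does not make a form a sum of such squares, as he later showed with the root lattice $E_6$ \cite{Mordell37}. One therefore considers only the set $\Sigma_\z(n)$ of forms in $n$ variables which are sums of squares of integral linear forms, and asks for the least number $g_\z(n)$ of squares that serves for all of them. The work of Mordell and Ko \cite{Ko37} gives $g_\z(n) = n+3$ for $n \leq 5$, while Kim and Oh \cite{KO97} found that $g_\z(6) = 10$.

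For general $n$, Icaza \cite{Icaza96} obtained an explicit superexponential upper bound, which Kim and Oh \cite{KO05} reduced to $O(3^{n/2} n\log n)$. The first subexponential bound is due to Beli, Chan, Icaza and Liu \cite{BCIL}, and it covers hermitian forms too. To state it, let $E$ be $\q$ or an imaginary quadratic field, with ring of integers $\oo$, and write $*$ for complex conjugation. The \emph{norm} of a linear form $\ell$ is the hermitian form $\ell\ell^*$. Let $\Sigma_\oo^*(n)$ consist of the finite sums of norms of linear forms in $n$ variables over $\oo$, and put
$$g_\oo^*(n) := \min\{g : \mbox{each member of $\Sigma_\oo^*(n)$ is a sum of $g$ such norms}\}.$$
Norms are squares when $E = \q$, so $g_\z^*(n) = g_\z(n)$. Theorem 1.1 of \cite{BCIL} asserts that if $E$ has class number 1, then
\begin{equation} \label{old}
g_\oo^*(n) = O\bigl(e^{(k_E + \varepsilon)\sqrt n}\bigr) \quad \mbox{ for every } \varepsilon > 0.
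\end{equation}
Here $k_E = (4 + 4\sqrt 2)\sqrt{\beta_E} > 0$, and $\beta_E^{[E:\q]}$ is the Euclidean minimum of $E$.

The proof of \eqref{old} in \cite{BCIL} develops a balanced form of Hermite-Korkin-Zolotarev reduction. It also draws on estimates for Hermite constants, on Perron's asymptotics for the coefficients of a power series, and on representation theorems for binary forms, which in the hermitian case come from local theory and neighbors of lattices. Chan and Icaza \cite{CI} carried this method over to totally real fields of class number 1. Kr\'asensk\'y and Yatsyna \cite{KrY} then treated sums of squares over arbitrary orders by a short reduction to $\z$, which takes \eqref{old} as an input. For imaginary quadratic fields of any class number there is an explicit bound of Liu \cite{Liu}. We know of no earlier improvement of \eqref{old} for $\z$, and of no proof of it that avoids reduction theory.

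In this paper we prove the following theorem. Its right-hand side grows polynomially in $n$, so it implies \eqref{old} at once.

\begin{thm} \label{main}
Let $\oo$ be the ring of integers of a field $E$ which is either $\q$ or imaginary quadratic, and let $d = [E:\q]$. For every $n \geq 1$,
$$g_\oo^*(n) \leq \bigl(8dn\log_2(4dn)\bigr)^2.$$
\end{thm}

The only result from the literature that the proof needs is Lagrange's theorem. It shows that any number of copies of a single norm can be replaced by four norms, so it is enough to bound the number of \emph{different} norms in some representation. We do this for a representation with as \emph{many} nonzero terms as possible. Maximality forces the linear forms involved to have few signed sums, and consequently their norms have few subset sums. On the other hand, the representation can be chosen so that all the subset sums of the norms are distinct. Comparing the two counts gives the theorem.

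Two of the counting devices are borrowed. The exchange argument which makes the subset sums distinct (Lemma \ref{distinct}) is that of Eisenbrand and Shmonin \cite{ES}, from their work on Carath\'eodory bounds for integer cones. The use of a maximal dissociated set in Proposition \ref{count} is standard in additive combinatorics; see, for example, \cite{LY}. The general bounds of \cite{ES} depend on the size of the entries, which is unbounded in our problem. The step that removes this dependence, and which we believe to be new, is Lemma \ref{signed}. Our argument always starts from a given representation. It therefore does not recover a further result of \cite{BCIL}, that positive definite forms with large minimum belong to $\Sigma_\oo^*(n)$, or the application of that result to $s$-integrable lattices.

The paper is arranged as follows. Section \ref{extremal} defines extremal decompositions and establishes their two properties, and Section \ref{mainresults} completes the proof of Theorem \ref{main}. Section \ref{pythagoras} records a consequence for Pythagoras numbers. The Appendix shows that the same proof applies to lattices over totally real fields and CM fields.

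\section{Extremal decompositions} \label{extremal}

Let $E$, $\oo$ and $d$ be as in Theorem \ref{main}. We identify a hermitian form $\sum a_{ij}x_ix_j^*$ with its Gram matrix $(a_{ij})$, and a linear form over $\oo$ with its column of coefficients $\bv \in \oo^n$. The norm of this linear form is then the matrix $\bv\bv^*$, where $\bv^*$ is the conjugate transpose of $\bv$. If $\bv \neq 0$, then $\tr(\bv\bv^*)$ is a positive integer.

\begin{defn}
A \emph{decomposition} of a nonzero $M \in \Sigma_\oo^*(n)$ is an expression
\begin{equation} \label{decomp}
M = \sum_{j=1}^r m_j\, \bv_j\bv_j^*
\end{equation}
in which the $m_j$ are positive integers and the $\bv_j$ are nonzero vectors in $\oo^n$, not necessarily distinct. Its \emph{weight} is $m_1 + \cdots + m_r$ and its \emph{length} is $r$. It is \emph{extremal} if it has the largest weight among all decompositions of $M$, and the smallest length among those of that weight.
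\end{defn}

Taking traces in \eqref{decomp} shows that the weight is at most $\tr M$. Hence every nonzero $M \in \Sigma_\oo^*(n)$ has an extremal decomposition. To the vectors $\bv_1, \ldots, \bv_r$ we attach their set of signed sums
\begin{equation} \label{W}
W := \Bigl\{\sum_{j=1}^r a_j\bv_j : a_1, \ldots, a_r \in \{-1, 0, 1\}\Bigr\}.
\end{equation}

\begin{lem} \label{signed}
If \eqref{decomp} is extremal, then $|W| \leq (3r)^{dn}$.
\end{lem}
\begin{proof}
The group $\oo^n/3r\oo^n$ has order $(3r)^{dn}$, so it suffices to show that distinct elements of $W$ are incongruent modulo $3r$. Suppose that two of them are congruent. Their difference gives a relation
$$\sum_{j=1}^r c_j\bv_j = 3r\,\bu, \qquad 0 \neq \bu \in \oo^n,$$
with $c_j \in \z$ and $|c_j| \leq 2$. Put $s = 6r - \sum_j c_j^2$, so that $s \geq 2r$. Expanding and using the relation, we find
\begin{equation} \label{reflection}
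\begin{split}
\sum_{j=1}^r (\bv_j - c_j\bu)(\bv_j - c_j\bu)^* & = \sum_{j=1}^r \bv_j\bv_j^* - (3r\bu)\bu^* - \bu(3r\bu)^* + \sum_{j=1}^r c_j^2\,\bu\bu^* \\
 & = \sum_{j=1}^r \bv_j\bv_j^* - s\,\bu\bu^*.
\end{split}
\end{equation}
Therefore
$$M = \sum_{j=1}^r (m_j - 1)\,\bv_j\bv_j^* + \sum_{j=1}^r (\bv_j - c_j\bu)(\bv_j - c_j\bu)^* + s\,\bu\bu^*.$$
Once the zero terms are deleted, this is a decomposition of $M$ of weight at least $\sum_j m_j - r + s > \sum_j m_j$. This contradicts the maximality of the weight.
\end{proof}

Identity \eqref{reflection} is an instance of the classical device of changing a representation by a rational reflection. Here the reflection is in the vector $(c_1, \ldots, c_r, 1, \ldots, 1) \in \z^{r+s}$, whose squared length is $6r$.

\begin{lem} \label{distinct}
If \eqref{decomp} is extremal, then the $2^r$ matrices $\sum_{j \in A} \bv_j\bv_j^*$, for $A \subseteq \{1, \ldots, r\}$, are distinct.
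\end{lem}
\begin{proof}
Suppose that two different subsets $A$ and $B$ give the same matrix. After removing their common elements we may assume that they are disjoint, and by symmetry that $|A| \leq |B|$. Then $B$ is nonempty, and comparing traces shows that $A$ is nonempty as well. Let $t = \min_{j \in A} m_j$. In \eqref{decomp}, subtract $t$ from $m_j$ for each $j \in A$ and add $t$ to $m_j$ for each $j \in B$. The sum is still $M$, no coefficient is negative, and at least one has become zero. Deleting the zero terms leaves a shorter decomposition, whose weight has changed by $t(|B| - |A|) \geq 0$. This contradicts extremality.
\end{proof}

\section{Main results} \label{mainresults}

It remains to bound the number of subset sums of the norms in terms of $|W|$. This step does not use extremality.

\begin{prop} \label{count}
Let $\bv_1, \ldots, \bv_r \in \oo^n$, and define $W$ by \eqref{W}. As $A$ runs over the subsets of $\{1, \ldots, r\}$, the matrix $\sum_{j \in A}\bv_j\bv_j^*$ takes at most $|W|^{\log_2|W|}$ values.
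\end{prop}
\begin{proof}
Call a set $J \subseteq \{1, \ldots, r\}$ \emph{dissociated} if the $2^{|J|}$ vectors $\sum_{i \in B}\bv_i$, for $B \subseteq J$, are distinct. Fix a maximal dissociated set $J$. Since these vectors lie in $W$, we have $|J| \leq \log_2|W|$.

Every $\bv_j$ can be written as
$$\bv_j = \sum_{i \in J} a_{ij}\bv_i, \qquad a_{ij} \in \{-1, 0, 1\}.$$
This is trivial for $j \in J$. If $j \notin J$, then by maximality two different subsets of $J \cup \{j\}$ give the same sum. Exactly one of them contains $j$, because $J$ is dissociated, and we solve for $\bv_j$.

Substituting this expression into the first factor of $\bv_j\bv_j^*$ gives
$$\sum_{j \in A}\bv_j\bv_j^* = \sum_{i \in J}\bv_i\Bigl(\sum_{j \in A} a_{ij}\bv_j\Bigr)^{*}.$$
Each of the $|J|$ vectors in parentheses belongs to $W$. So the right-hand side takes at most $|W|^{|J|}$ values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
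Let $0 \neq M \in \Sigma_\oo^*(n)$, and let \eqref{decomp} be an extremal decomposition of $M$. Lemma \ref{distinct} and Proposition \ref{count} give $2^r \leq |W|^{\log_2|W|}$, that is, $\sqrt r \leq \log_2|W|$. By Lemma \ref{signed},
\begin{equation} \label{key}
\sqrt r \leq dn\log_2(3r).
\end{equation}
To solve this for $r$, apply $\ln y \leq y/e$ with $y = (3r)^{1/4}$ to get $\log_2(3r) \leq 3r^{1/4}$. Then \eqref{key} implies $r \leq (3dn)^4$, and so $3r \leq (4dn)^4$. Inserting this back into \eqref{key} yields
$$r \leq \bigl(4dn\log_2(4dn)\bigr)^2.$$

Finally, by Lagrange's theorem we can write $m_j = b_{j1}^2 + \cdots + b_{j4}^2$ with $b_{jk} \in \z$. Hence
$$M = \sum_{j=1}^r\sum_{k=1}^4 (b_{jk}\bv_j)(b_{jk}\bv_j)^*$$
is a sum of $4r \leq \bigl(8dn\log_2(4dn)\bigr)^2$ norms.
\end{proof}

\section{Pythagoras numbers} \label{pythagoras}

For a commutative ring $R$, define $g_R(n)$ in the same way as $g_\z(n)$, using squares of linear forms over $R$. The number $g_R(1)$ is the Pythagoras number of $R$. Let $R$ be an order in a number field of degree $d$. Kala and Yatsyna \cite{KaY} bounded its Pythagoras number in terms of $d$ alone. Kr\'asensk\'y and Yatsyna \cite[Theorem 1.1]{KrY} proved that
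\begin{equation} \label{descent}
g_R(n) \leq g_\z(dn) \quad \mbox{ for all } n \geq 1,
\end{equation}
and deduced from \eqref{old} a bound that is exponential in $\sqrt{dn}$. That bound can now be replaced by a polynomial one.

\begin{cor}
If $R$ is an order in a number field of degree $d$, then $g_R(n) \leq \bigl(8dn\log_2(4dn)\bigr)^2$. In particular, the Pythagoras number of $R$ is at most $\bigl(8d\log_2(4d)\bigr)^2$.
\end{cor}
\begin{proof}
Combine \eqref{descent} with Theorem \ref{main} for $E = \q$ and $dn$ variables.
\end{proof}

\appendix

\section{Lattices over totally real and CM fields}

The Appendix of \cite{BCIL} shows that the analogue of $g_\oo^*(n)$ for hermitian lattices over a CM field is finite. Our argument gives the polynomial bound in that setting also.

Let $E$ be a totally real field or a CM field, of degree $d$ over $\q$ and with ring of integers $\oo$. Let $*$ be complex conjugation on $E$. By a lattice of rank $n$ we mean a finitely generated $\oo$-module $L$, free or not, which spans an $n$-dimensional positive definite hermitian space $(V, h)$ over $E$. Let $I_g$ be the lattice $\oo^g$ with the standard hermitian form. Then $L$ is represented by $I_g$ precisely when there are $\phi_1, \ldots, \phi_g \in \mathrm{Hom}_\oo(L, \oo)$ such that
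\begin{equation} \label{lattice}
h(\bx, \by) = \sum_{j=1}^g \phi_j(\bx)\phi_j(\by)^* \quad \mbox{ for all } \bx, \by \in L.
\end{equation}

\begin{thm}
If a lattice $L$ of rank $n$ is represented by some $I_m$, then it is represented by $I_g$ for some $g \leq \bigl(8dn\log_2(4dn)\bigr)^2$.
\end{thm}
\begin{proof}
Choose a basis $\be_1, \ldots, \be_n$ of $V$ inside $L$, and let $M = (h(\be_i, \be_j))$. The columns $(\phi(\be_1), \ldots, \phi(\be_n))^t$, for $\phi \in \mathrm{Hom}_\oo(L, \oo)$, form a subgroup $\Gamma$ of $\oo^n$. Both sides of \eqref{lattice} extend to sesquilinear forms on $V$, so it is enough to check \eqref{lattice} on the basis. Thus $L$ is represented by $I_g$ if and only if $M$ is a sum of $g$ matrices $\bv\bv^*$ with $\bv \in \Gamma$.

Sections \ref{extremal} and \ref{mainresults} use only two facts about the additive group $\oo^n$. The first is that its quotient modulo a positive integer $k$ has at most $k^{dn}$ elements. This holds for $\Gamma$, which is free abelian of rank at most $dn$. The second is that an additive function on matrices, there the trace, takes a positive integer value at $\bv\bv^*$ whenever $\bv \neq 0$. Here $\Tr_{E/\q}\circ\tr$ has this property, since $\Tr_{E/\q}(aa^*) = \sum_{\sigma : E \to \mathbb C}|\sigma(a)|^2$ is a positive integer for $0 \neq a \in \oo$. The proof of Theorem \ref{main} therefore applies with $\Gamma$ in place of $\oo^n$ and $\Tr_{E/\q}\circ\tr$ in place of $\tr$.
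\end{proof}

\begin{thebibliography}{99}

\bibitem{BCIL} C. N. Beli, W. K. Chan, M. I. Icaza and J. Liu, {\em On a Waring's problem for integral quadratic and hermitian forms}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5505--5527; arXiv:1702.08854.

\bibitem{CI} W. K. Chan and M. I. Icaza, {\em Hermite reduction and a Waring's problem for integral quadratic forms over number fields}, Trans. Amer. Math. Soc. \textbf{374} (2021), 2967--2985; arXiv:2007.06454.

\bibitem{ES} F. Eisenbrand and G. Shmonin, {\em Carath\'eodory bounds for integer cones}, Oper. Res. Lett. \textbf{34} (2006), 564--568.

\bibitem{Icaza96} M. I. Icaza, {\em Sums of squares of integral linear forms}, Acta Arith. \textbf{74} (1996), 231--240.

\bibitem{KaY} V. Kala and P. Yatsyna, {\em Lifting problem for universal quadratic forms}, Adv. Math. \textbf{377} (2021), 107497.

\bibitem{KO97} M.-H. Kim and B.-K. Oh, {\em Representations of positive definite senary integral quadratic forms by a sum of squares}, J. Number Theory \textbf{63} (1997), 89--100.

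\bibitem{KO05} M.-H. Kim and B.-K. Oh, {\em Representations of integral quadratic forms by sums of squares}, Math. Z. \textbf{250} (2005), 427--442.

\bibitem{Ko37} C. Ko, {\em On the representation of a quadratic form as a sum of squares of linear forms}, Quart. J. Math. Oxford \textbf{8} (1937), 81--98.

\bibitem{KrY} J. Kr\'asensk\'y and P. Yatsyna, {\em On quadratic Waring's problem in totally real number fields}, Proc. Amer. Math. Soc. \textbf{151} (2023), 1471--1485; arXiv:2112.15243.

\bibitem{LY} V. F. Lev and R. Yuster, {\em On the size of dissociated bases}, Electron. J. Combin. \textbf{18} (2011); arXiv:1005.0155.

\bibitem{Liu} J. Liu, {\em On a Waring's problem for Hermitian lattices}, Bull. Sci. Math. \textbf{174} (2022).

\bibitem{Mordell30} L. J. Mordell, {\em A new Waring's problem with squares of linear forms}, Quart. J. Math. Oxford \textbf{1} (1930), 276--288.

\bibitem{Mordell37} L. J. Mordell, {\em The representation of a definite quadratic form as a sum of two others}, Ann. of Math. (2) \textbf{38} (1937), 751--757.

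\end{thebibliography}

\end{document}
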